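\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\epsilon}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}

\title{Domino tilings as factors of iid in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $d\ge 3$ the domino tilings of $\Z^d$ have a unique measure of maximal entropy, that this measure is the limit of the uniform tilings of tori, and that it is a factor of iid. The model has no known monotonicity. The role of stochastic domination is taken by a concentration inequality, which we obtain by moving domain walls along the paths of the double dimer model.
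\end{abstract}

\section{Introduction}

A random subgraph of a graph is a \emph{factor of iid} (fiid) if it can be read off from iid uniform labels of the vertices by a measurable rule that commutes with the automorphisms. Tim\'ar \cite{Ti} showed that on an amenable graph this holds for every limit of finite models that are compatible with stochastic domination, such as the Uniform Spanning Forest and the Ising and FK models. One samples the model in the pieces of a hyperfinite exhaustion and corrects the sample whenever pieces merge. Monotonicity provides the limit measure, and it also makes the corrections stop. The question mentioned in \cite{Ti} about the Free Uniform Spanning Forest of a general graph has since been answered in \cite{OAI}, where invariant strongly Rayleigh processes on groups are also shown to be fiid.

A classical model that is out of reach of both methods is the uniform perfect matching, or domino tiling, of $\Z^d$. For $d=2$ it is a close relative of the uniform spanning tree, it has a monotone height function and determinantal correlations, and it has a unique measure of maximal entropy \cite{BP,Sh}. None of this structure is available for $d\ge3$. As far as we know, it has been open there even whether the uniform tilings of large tori converge. Chandgotia, Sheffield and Wolfram \cite{CSW} developed the variational theory for $d=3$, and left the uniqueness of the measure of maximal entropy as an open problem. Taggi \cite{Ta} and Quitmann and Taggi \cite{QT} proved that monomers have long range order and that the union of two independent tilings of a torus has macroscopic loops. So one cannot hope to compare two samples by flipping only short loops, as in \cite{Be}.

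Throughout the paper $d\ge3$. Let $\mu_n$ be the uniform measure on the perfect matchings of the torus $\T_n=(\Z/2n\Z)^d$.

\begin{theorem}\label{unique}
Among all periodic measures on the perfect matchings of $\Z^d$ there is exactly one of maximal entropy. It is the weak limit $\mu$ of the $\mu_n$. Moreover, $\mu\otimes\mu$ is the only periodic measure of maximal entropy on pairs of perfect matchings.
\end{theorem}

\begin{theorem}\label{fiid}
The measure $\mu$ is a factor of iid, by a rule that commutes with all automorphisms of $\Z^d$.
\end{theorem}

By Ornstein theory \cite{OW}, the translation action on $\mu$ is therefore isomorphic to a Bernoulli shift with finitely many symbols. Theorem \ref{fiid} is not a formal consequence of uniqueness; see \cite{Au} for the general relation between the two properties. We derive it from the next theorem. Lipschitz constants refer to the number of edges in which two edge sets differ.

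\begin{theorem}\label{conc}
For every $\eps>0$ there is a $c>0$ such that for all large $n$ and every $1$-Lipschitz function $F$ on the perfect matchings of $\T_n$,
$$\mu_n\bigl(|F-\mu_n(F)|>\eps|\T_n|\bigr)\le e^{-c|\T_n|}.$$
\end{theorem}

The proofs rest on one geometric fact. If the union of two tilings has at least two infinite paths, then each of them meets another one at a \emph{switch}, a unit cube inside which the four rays can be reconnected in all three possible ways. This is where $d\ge3$ is used. Suppose that reversing a path changes some Lipschitz function at a linear rate. We will see that two rays which can be joined must then have opposite rates, and three numbers cannot be pairwise opposite unless they vanish. The case of a single infinite path, which would fill a positive fraction of space, is handled by reflection positivity.

Section \ref{defs} fixes the notation and collects standard facts. Switches are constructed in Section \ref{sec.switch}. Theorems \ref{unique}, \ref{conc} and \ref{fiid} are proved in Sections \ref{sec.unique}, \ref{sec.conc} and \ref{sec.fiid}, respectively.

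\section{Definitions}\label{defs}

Call a vertex black if the sum of its coordinates is even, and white otherwise. Let $X$ be the set of perfect matchings of $\Z^d$, and $X_n$ that of $\T_n$. For a finite vertex set $\Lambda$ let $E(\Lambda)$ be the set of edges that meet $\Lambda$, and let $\Omega_\Lambda$ consist of the subsets of $E(\Lambda)$ that cover every vertex of $\Lambda$ exactly once. By submultiplicativity, $h=\lim|\Lambda|^{-1}\log|\Omega_\Lambda|$ exists along cubes.

A measure $\lambda$ on $X^k$ is \emph{periodic} if it is invariant under $P\Z^d$ for some even $P$. Its entropy is the limit of $|\Lambda|^{-1}H(\lambda|_{E(\Lambda)})$ along cubes, where $H$ is Shannon entropy. This is also the infimum over cubes whose side is divisible by $P$, and it is at most $kh$. Call $\lambda$ \emph{maximal} if it is periodic with entropy $kh$. Marginals and almost all ergodic components of a maximal measure are maximal.

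A \emph{finite modification} of a configuration is one that differs from it in finitely many edges. By the Lanford--Ruelle theorem (\cite[Chapter 4]{Ru}, \cite{BS}) a maximal measure is \emph{Gibbs}: given the configuration outside a finite edge set, all its completions in $X^k$ are equally likely. In particular, a property that holds almost surely holds almost surely for all finite modifications in $X^k$.

A \emph{reflection} is a map $\theta$ that replaces one coordinate $u_i$ by $2c+1-u_i$, $c\in\Z$. It exchanges the two colors. On $\T_n$ it exchanges two halves and fixes the edges between them. Let $\Phi,\Psi$ be real functions of the edges that meet one half. Conditioning on the fixed edges shows that
\begin{equation}\label{RP}
\langle\Phi,\Psi\rangle=\sum_x\Phi(\theta x)\Psi(x)\quad\text{is symmetric and positive semidefinite,}
\end{equation}
where $x$ runs over all $k$-tuples of edge sets. This is \emph{reflection positivity}; for dimers it goes back to \cite{HL}.

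If $L$ divides $n$, tile $\T_n$ by \emph{blocks}, the translates of $[1,L]^d$ by $L\Z^d$. For a block $t$ let $\theta_t$ be the composition of reflections in block faces that takes $t$ to $[1,L]^d$. The \emph{chessboard estimate} (\cite{FILS}, \cite[Theorem 5.8]{Bi}) follows from \eqref{RP}. It says that for nonnegative functions $\phi_t$ of the edges in $E([1,L]^d)$,
\begin{equation}\label{chess}
\sum_x\prod_t\phi_t(\theta_tx)\le\prod_t\Bigl(\sum_x\prod_{t'}\phi_t(\theta_{t'}x)\Bigr)^{(L/2n)^d}.
\end{equation}

\begin{lemma}\label{ext}
(1) Let $\Lambda=[1,n]^d$. Every measure $\kappa$ on $\Omega_\Lambda^k$ is the marginal of a measure $\hat\kappa$ on $X_n^k$ with $H(\hat\kappa)\ge2^dH(\kappa)-O(n^{d-1})$. In particular $\log|X_n|=(h+o(1))|\T_n|$.

(2) Consider $P\Z^d$-invariant laws of $k$-tuples of edge sets of growing tori $\T_n$, with entropy at least $(kh-o(1))|\T_n|$. Every weak limit of them that is supported on $X^k$ is maximal.
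\end{lemma}

\begin{proof}
(1) The torus consists of $2^d$ mirror images of $\Lambda$. Sample the edges leaving $\Lambda$ from $\kappa$ and reflect them. Fill the $2^d$ cubes with conditionally independent samples from $\kappa$, suitably reflected. For the last claim take $\kappa$ uniform, and note that $|X_n|\le|\Omega_\Lambda|^{2^d}$.

(2) Cover the torus by translates of a fixed cube and use subadditivity of entropy.
\end{proof}

For $x,y\in X$ the multigraph $U=x+y$ is $2$-regular. Its components are doubled edges, cycles, and bi-infinite paths, which we call \emph{lines}. Write $N$ for the number of lines. A line consists of two \emph{rays}; rays that eventually coincide define the same \emph{end}. Orient the edges of $x$ from black to white and those of $y$ from white to black. Choosing $(x,y)$ with a given sum $U$ is then the same as orienting each cycle and line. To \emph{flip} a set of edges of $U$ means to exchange their membership in $x$ and $y$, that is, to reverse them. A \emph{rewiring} of $U$ is a $2$-regular multigraph that is a finite modification of $U$. It has the same ends as $U$, possibly paired into lines differently.

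A \emph{flow} is a bounded antisymmetric function $j$ on the oriented edges. We identify an edge set with the flow that sends a unit along each of its edges from black to white. For a cube $Q$ let $J(Q)\in\R^d$ have coordinates $\sum_{u\in Q}j(u,u+e_i)$. Set
$$\|j\|_r=\limsup_{R\to\infty}R^{-d}\sum_Q|J(Q)|,$$
where $Q$ runs over the translates of $[1,r]^d$ by $r\Z^d$ that meet $[-R,R]^d$. Call $j$ \emph{null} if $\inf_r\|j\|_r=0$. Since $\|j\|_{rr'}\le\|j\|_r$, null flows form a vector space. For a periodic random matching, $J(Q)/|Q|$ converges along large cubes to the \emph{mean current}, by the ergodic theorem. If the mean current vanishes almost surely, then the matching is almost surely null.

The letters $c$ and $C$ denote positive constants.

\section{Switches in the double dimer model}\label{sec.switch}

In this section $\nu$ is a maximal measure on $X^k$, $k\ge2$, and $x,y$ are two of its coordinates. Let $\nu_q$ be obtained from $\nu$ by flipping each line independently with probability $q$. This operation comes from Sheffield's cluster swapping \cite{Sh}, and was used for $d=3$ in \cite{CSW}.

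\begin{lemma}\label{flip}
(1) Given $U$, the orientation of the lines and the remaining coordinates, the cycles are oriented independently and uniformly.

(2) Each $\nu_q$ is maximal.

(3) A property of $U$ that holds almost surely holds almost surely for all rewirings of $U$.
\end{lemma}

\begin{proof}
(1) By the Gibbs property, flipping a cycle preserves $\nu$.

(2) The original configuration in $E(\Lambda)$ is determined by the new one and by knowing which of the edges leaving $\Lambda$ were flipped. So the entropy drops by at most a surface term.

(3) Under $\nu_{1/2}$ all cycles and lines are oriented independently given $U$, and this measure is Gibbs. Hence an almost sure property persists if we reorient finitely many components and then make a finite modification. Let $U'$ be a rewiring of $U$. The two graphs share all but finitely many components. The ends of the other components form a finite set with two pairings, one from $U$ and one from $U'$. The union of two pairings is bipartite, so we can label these ends ``in'' and ``out'' with different labels in each pair. This gives orientations of $U$ and $U'$ that are finite modifications of each other.
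\end{proof}

View the configuration from a uniform vertex of $[1,P]^d$, on the event that this vertex is on a line. Moving the root one step along its line preserves this measure, by the Mass Transport Principle. So Birkhoff's theorem applies along lines. Almost surely, a bounded $P\Z^d$-equivariant function of the vertices has the same average along both rays of each line. If the function is nonnegative, this average is positive unless the function vanishes on the line.

\begin{lemma}\label{rays}
The following hold almost surely for every line.

(1) For every $r$, the vertices of one ray that are within distance $r$ of the other ray have frequency $0$ along the first ray.

(2) The unit flow along either ray is null.
\end{lemma}

\begin{proof}
(1) Let $\phi_s(u)=1$ if some vertex within distance $r$ of $u$ lies on the line of $u$, more than $s$ steps away, and $\phi_s(u)=0$ otherwise. Then $\phi_s\downarrow0$, so its averages along the line tend to $0$ as $s\to\infty$. The vertices in question have $\phi_s=1$, with finitely many exceptions.

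(2) The steps of the line have an average, its velocity. If this is not zero, the ray has $O(R)$ vertices in $[-R,R]^d$ and the claim is clear. Otherwise fix $\eps>0$. Let $\delta_s$ be the density in $\Z^d$ of the vertices on lines of zero velocity from which $s$ steps give a displacement larger than $\eps s$. Then $\E\delta_s\to0$. For a cube $Q$ of side $r$, the vector $J(Q)$ equals, up to $O(sr^{d-1})$, the sum over the vertices of the ray in $Q$ of the average of the next $s$ steps. Hence $\|j\|_r\le C(\eps+\delta_s+s/r)$, which can be made arbitrarily small.
\end{proof}

The next lemma is a soft version of the patching theorem of \cite{CSW}. The \emph{charge} of a finite vertex set is its number of black vertices minus its number of white ones.

\begin{lemma}\label{patch}
Let $m$ be a null matching of $\Z^d$ that leaves a finite set uncovered. Let $D$ be a finite vertex set of the same charge, such that $\Z^d\setminus D$ has a perfect matching. Then some finite modification of $m$ is a perfect matching of $\Z^d\setminus D$.
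\end{lemma}

\begin{proof}
Among the finite modifications of $m$ that are matchings of $\Z^d\setminus D$, take one with the fewest uncovered vertices, and call it $m$ again. Its uncovered vertices outside $D$ have charge $0$. Suppose that there are some, so there is a black one $u_0$ and a white one $v_0$.

In $\Z^d\setminus D$, direct the unmatched edges from black to white and the matched ones from white to black. Let $A$ be the set of vertices reachable from $u_0$. By minimality $A$ contains no uncovered white vertex. If $A$ were finite, its black vertices would have fewer neighbors than their own number, which is impossible since $\Z^d\setminus D$ has a perfect matching. Similarly, infinitely many vertices can reach $v_0$, and none of them is in $A$. So $A$ and $A^c$ are both infinite. With finitely many exceptions, each edge of $\Z^d$ between them is unmatched and has its white endpoint in $A$.

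Let $j$ be the flow of $m$ minus the flow that sends $1/2d$ along every edge from black to white. It is null, and divergence free outside a finite set. It sends $1/2d$ from $A$ to $A^c$ along all but finitely many of the edges between them. Let $B$ be $A$ or $A^c$, and let $0\le\phi\le1$ be finitely supported. Summing the divergence against $\phi1_B$ gives
\begin{equation}\label{gauss}
\frac1{2d}\sum_{u\in B,\,v\notin B,\,u\sim v}\phi(u)\le\Bigl|\sum_{\{u,v\}\subset B,\,u\sim v}(\phi(u)-\phi(v))j(u,v)\Bigr|+C.
\end{equation}

Write $\Lambda_R=[-R,R]^d$. Let $p(R)$ be the number of edges of $\Lambda_R$ between $A$ and $A^c$, and let $w(R)=\min(|A\cap\Lambda_R|,|A^c\cap\Lambda_R|)$. Taking $\phi=1_{\Lambda_R}$ in \eqref{gauss} for both choices of $B$ gives
$$p(R)\le2d\bigl(w(R+1)-w(R)\bigr)+C\quad\text{and}\quad p(R)\le CR^{d-1}.$$
The isoperimetric inequality in a cube \cite{BL} gives $p(R)\ge cw(R)^{1-1/d}$. Since $w(R)\to\infty$, these imply $w(R)\ge cR^d$, and hence $p(R)\ge cR^{d-1}$, for large $R$.

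Now take $B=A$ and $\phi(u)=\phi_0(u/R)$, where $\phi_0$ is smooth, equals $1$ on $[-1,1]^d$ and vanishes outside $[-2,2]^d$. The left side of \eqref{gauss} is at least $cR^{d-1}$. Split the right side over the grid cubes $Q$ of side $r$. Only $O(R^{d-1})$ of the relevant cubes meet an edge between $A$ and $A^c$, and each contributes $O(r^d/R)$. Every other cube contributes $O(|J(Q)|/R+r^{d+1}/R^2)$. Letting $R\to\infty$ we get $c\le C\|j\|_r$ for every $r$, a contradiction.
\end{proof}

\begin{definition}
Let $K=\{0,1\}^3\times\{0\}^{d-3}$, and call $000,110,100,001$ its \emph{terminals}. A translate of $K$ is a \emph{switch} of $U$ if exactly four edges of $U$ leave it, counted with multiplicity, one at each terminal, and these lie on two distinct lines.
\end{definition}

The four rays that leave a switch can be paired in each of the three possible ways by a rewiring inside the switch. The three patterns are the following, where $=$ stands for a doubled edge:
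\begin{gather*}
000-100,\qquad110-010-011-001,\qquad101=111;\\
000-001,\qquad110-100,\qquad010=011,\qquad101=111;\\
000-010-110,\qquad100-101-001,\qquad011=111.
\end{gather*}

\begin{theorem}\label{switch}
Suppose that $x$ and $y$ are almost surely null. Then almost surely on the event $N\ge2$, every line passes through a switch. If two lines pass through a common switch, then for every $r$ the vertices of one that are within distance $r$ of the other have frequency $0$ along both of its rays.
\end{theorem}

\begin{proof}
Any ray of the first line can be joined to any ray of the second by a rewiring. So the second claim follows from Lemmas \ref{flip}(3) and \ref{rays}(1).

For the first claim, let $\gamma\ne\gamma'$ be lines. Pick a black vertex on each, flip the ray that enters it, and delete one of the two $x$-edges that it now has. We get a matching $x'$ with two uncovered white vertices and a matching $y'$ with two uncovered black vertices. Both are null by Lemma \ref{rays}(2). Put
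$$D_x=K\cup\{(-1,0,0),(2,1,0)\},\qquad D_y=K\cup\{(2,0,0),(-1,0,1)\},$$
with further coordinates equal to $0$. These sets have charges $-2$ and $2$. Each of them meets every straight line of direction $e_1$ in an interval, so their complements have perfect matchings. By Lemma \ref{patch} there are finite modifications $x''$ of $x'$ and $y''$ of $y'$ that are perfect matchings of $\Z^d\setminus D_x$ and of $\Z^d\setminus D_y$.

Add to $x''$ the two edges that join $D_x\setminus K$ to the terminals $000$ and $110$. Add to $y''$ the two edges that join $D_y\setminus K$ to $100$ and $001$. Now every vertex outside $K$ has one incoming and one outgoing edge. Four edges are oriented out of $K$ and none into it, so these four start disjoint infinite rays. Filling $K$ with one of the three patterns yields a rewiring $U^*$ of $U$ in which $K$ is a switch.

It remains to relate this switch to $\gamma$. We use the idea of indistinguishability from \cite{LS}. Define the \emph{rate} of an end as the frequency of vertices that belong to switches along it. In $U$, and by Lemma \ref{flip}(3) also in $U^*$, the two ends of a line have the same rate, which is positive if and only if the line passes through a switch.

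Each end has the same rate in $U$ and in $U^*$. Indeed, a cube far from the modified edges can change its status only if it is visited by two different ends that are paired in $U$ or in $U^*$. Such cubes have frequency $0$ by Lemma \ref{rays}(1).

Label the ends ``in'' and ``out'' by their orientation in $(x'',y'')$. The ends of $\gamma$ and $\gamma'$ are out, and every other line of $U$ has one end of each kind. The four ends attached to $K$ are out, and every other line of $U^*$ has one end of each kind. Start from an end of $\gamma$. If it is not attached to $K$, move to its partner in $U^*$, which is in, and then to the partner of that end in $U$, which is out. Continue in this way. The walk never repeats an end, because the $U$-partner of the starting end is out. It stays among the finitely many ends whose lines differ in $U$ and $U^*$. So it stops at an end attached to $K$. The rate is constant along the walk, and positive at its last end. Hence $\gamma$ passes through a switch.
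\end{proof}

\section{Uniqueness of the measure of maximal entropy}\label{sec.unique}

\begin{proof}[Proof of Theorem \ref{unique}]
We show that $X^k$ has a unique maximal measure, first for $k=1$ and then for $k=2$. The convergence of $\mu_n$ then follows from Lemma \ref{ext}.

Fix $L$ and a function $f$ of $k$-tuples of subsets of $E([1,L]^d)$, with $|f|\le1$. Put $f_t=f\circ\theta_t$, and let $\bar f$ be the average of the $f_t$ over the $2^d$ blocks in $[1,2L]^d$. For $n$ divisible by $2L$ let
$$Z_n(\beta)=\sum_{X_n^k}\exp\Bigl(\beta\sum_tf_t\Bigr),\qquad p_n(\beta)=(L/2n)^d\log Z_n(\beta),$$
and let $\lambda_{n,\beta}$ be the corresponding tilted measure on $X_n^k$. The $p_n$ are convex and $1$-Lipschitz. Pass to a subsequence along which $p_n\to p$ pointwise and $\mu_n\to\mu_0$ weakly. The measure $\mu_0$ is maximal by Lemma \ref{ext}. We will prove that
\begin{equation}\label{goal}
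\lambda(f)\le\mu_0^{\otimes k}(\bar f)\quad\text{for every maximal $2L\Z^d$-invariant $\lambda$ on $X^k$.}
\end{equation}
Applied to $f$ and $-f$, this shows that all such $\lambda$ agree on $f$. As $L$ may be any large multiple of two given periods, uniqueness follows.

\step{Step 1: a bound by the pressure.}
Let $a$ be the right derivative of $p$ at $0$. We claim that $\lambda(f)\le a$. Let $\mathcal T$ be the set of blocks in $\Lambda=[1,n]^d$ that are translates of $[1,L]^d$ by $2L\Z^d$. Let $Z'$ be the sum over $X_n^k$ of $\exp(\beta\sum_{t\in\mathcal T}f_t)$. By \eqref{chess},
$$\log Z'-\log Z_n(0)\le|\mathcal T|\,(p_n(\beta)-p_n(0)).$$
On the other hand, let $\kappa=\lambda|_{E(\Lambda)}$. By the variational inequality for entropy and Lemma \ref{ext}(1),
$$\log Z'\ge H(\hat\kappa)+\beta|\mathcal T|\lambda(f)\ge\log Z_n(0)+\beta|\mathcal T|\lambda(f)-o(n^d).$$
Hence $\beta\lambda(f)\le p(\beta)-p(0)$ for all $\beta>0$, which proves the claim. Applying it to reflected copies of $\lambda$ gives $\lambda(\bar f)\le a$ as well.

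\step{Step 2: an extremal measure.}
By convexity we can choose $\beta_j\downarrow0$ and $n_j\to\infty$ such that $\lambda_j=\lambda_{n_j,\beta_j}$ converges weakly to a measure $\lambda^+$ with $\lambda^+(\bar f)\ge a$. It is maximal by Lemma \ref{ext}(2). Step 1 applies to its ergodic components, so the ergodic average of $\bar f$ equals $a$, $\lambda^+$-almost surely.

Let $\theta$ be a reflection in a block face orthogonal to $e_i$. By \eqref{RP} and approximation, $\lambda^+(\Phi\cdot\Phi\circ\theta)\ge0$ for every bounded function $\Phi$ of a half-space bounded by that face. Take for $\Phi$ the $i'$th coordinate of the mean current of one of the matchings, where $i'\ne i$. It can be computed in the half-space, and $\Phi\circ\theta=-\Phi$ since $\theta$ exchanges the colors. So $\Phi=0$. Thus the matchings sampled from $\lambda^+$ are null, and the same argument applies to $\mu_0$.

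Let $(x,\omega)$ have law $\lambda^+$, where $\omega$ is the second matching if $k=2$ and is absent if $k=1$. Let $y$ be independent with law $\mu_0$. The joint law $\nu$ is maximal, and $(y,\omega)$ has law $\mu_0^{\otimes k}$; for $k=2$ this uses the case $k=1$. Let $\tilde x$ be obtained from $x$ by flipping all lines of $U=x+y$. By Lemma \ref{flip}(1), $(\tilde x,\omega,U)$ has the same law as $(y,\omega,U)$. So \eqref{goal} follows if we prove $\E\bar f(\tilde x,\omega)\ge a$. We do this separately on the invariant events $N\ne1$ and $N=1$. For $N=0$ there is nothing to prove.

\step{Step 3: at least two lines.}
Let $z$ be a sample from $\nu_q$, $0<q<1$, constructed from a sample of $\nu$. Write $z^\gamma$ for $z$ with the line $\gamma$ flipped. We evaluate $f_t$ on the coordinates $(x,\omega)$. For a vertex $u$ in block $t$ that lies on a line $\gamma$, set
$$\Delta(u)=\frac{f_t(z^\gamma)-f_t(z)}{|\gamma\cap t|},$$
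and set $\Delta(u)=0$ off the lines. Let $\bar\Delta(\gamma)$ be the average of $\Delta$ along either ray of $\gamma$. As in the proof of Theorem \ref{switch}, Lemma \ref{rays}(1) shows that the average along a given end is not changed by a finite modification of $z$.

Suppose that $N\ge2$. By Theorem \ref{switch}, every line $\gamma$ meets another line $\gamma'$ at a switch. A finite modification joins the incoming ray of each of them to the outgoing ray of the other. Since $\nu_q$ is Gibbs, the two ends of a new line have equal averages, so $\bar\Delta(\gamma)=\bar\Delta(\gamma')$. The same equality holds in $z^{\gamma'}$, because flipping one line preserves the null sets of $\nu_q$. This flip changes the sign of $\bar\Delta(\gamma')$. It does not change $\bar\Delta(\gamma)$, by the second part of Theorem \ref{switch}. Hence $\bar\Delta(\gamma)=0$ for every line.

Let $\xi(u)=-1$ if $u$ is on a line that was flipped in the construction of $z$, and $\xi(u)=1$ otherwise. Russo's formula gives
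$$\frac{d}{dq}\,\E[\bar f(z);N\ge2]=2^{-d}\sum_{u\in[1,2L]^d}\E[\xi(u)\Delta(u);N\ge2].$$
As $\xi$ is constant on lines, we may replace $\Delta$ by $\bar\Delta$ here. So the derivative vanishes. Comparing $q=0$ and $q=1$ gives $\E[\bar f(\tilde x,\omega);N\ge2]=a\,\Prob(N\ge2)$.

\step{Step 4: exactly one line.}
Suppose that for some $\eps>0$, with positive probability $N=1$ and the ergodic average of $\bar f(\tilde x,\omega)$ is less than $a-2\eps$. For $\ell<R$ divisible by $2L$, let $Q_i=[1,\ell]^d+Re_i$, $i=1,2,3$. Let $\mathcal E_i$ be the event that the average of $f_t$ over the blocks of $Q_i$ is less than $a-\eps$. Then $\lambda^+(\mathcal E_i)\to0$ as $\ell\to\infty$, and this probability does not depend on $R$.

Choose independent uniform vertices $u_i\in Q_i$. A unique line has positive density. So by the ergodic theorem there is a $c>0$ such that, for all large $\ell$ and all $R$, the following has probability at least $4c$: we have $N=1$, all three $u_i$ are on the line, and $(\tilde x,\omega)\in\mathcal E_1\cap\mathcal E_2\cap\mathcal E_3$.

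Fix $\ell$. Consider the shortest segment of the line that contains all its edges in $E(Q_i)$. The law of its length does not depend on $R$. So for large $R$ the three segments are disjoint, except on an event of probability $c$, and then one of them lies between the other two. Therefore there are an index $i$, vertices $u,v$ in the other two cubes, and a number $s$, such that the following local event has probability more than $c/2$: the vertices $u$ and $v$ are joined by a path of $U$ of length at most $s$, and flipping this path turns $(x,\omega)$ into an element of $\mathcal E_i$.

The same bound holds under $\lambda_j\otimes\mu_{n_j}$ for large $j$. Let $Z(S;\mathcal E)$ be the total tilted weight of the configurations $(x,\omega)\in\mathcal E$ on $\T_{n_j}$, when we drop the matching constraint for $x$ at the vertices of $S$. We omit $\mathcal E$ if it is the sure event, and put $Z=Z(\emptyset)$. By \eqref{chess}, $Z(S)\le C^{|S|}Z$, where $C$ depends only on $d$ and $L$. The same holds for the untilted count of $y$. Some reflection $\theta$ in a block face has $Q_i$ on one side and $u,v$ on the other. So Cauchy--Schwarz for \eqref{RP} gives
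$$Z(\{u,v\};\mathcal E_i)\le Z(\{u,v,\theta u,\theta v\})^{1/2}\,Z(\emptyset;\mathcal E_i\cap\theta\mathcal E_i)^{1/2}\le C^2\lambda_j(\mathcal E_i)^{1/2}Z.$$
Flipping the path is at most two-to-one, and it changes the weight by a factor of at most $e^{4\beta_js}$. Hence
$$c/2\le2e^{4\beta_js}C^4\lambda_j(\mathcal E_i)^{1/2}.$$
Letting $j\to\infty$ and then $\ell\to\infty$ gives a contradiction. So on $N=1$ the ergodic average of $\bar f(\tilde x,\omega)$ is at least $a$, and \eqref{goal} is proved.
\end{proof}

By uniqueness, $\mu$ is invariant under all automorphisms of $\Z^d$, and $\mu\otimes\mu$ is ergodic under every $P\Z^d$. By Step 2, a sample from $\mu$ is null. For the concentration inequality we have to exclude a single line altogether.

\begin{lemma}\label{notone}
Under $\mu\otimes\mu$, almost surely $N\ne1$. Consequently every line passes through a switch.
\end{lemma}

\begin{proof}
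For $S\subset\T_n$, count the pairs $(x,y)$ of edge sets in which the vertices of $S$ have degree $2$ in $x$ and $0$ in $y$, and all other vertices have degree $1$ in both. Let $W_n(S)$ be this number divided by $|X_n|^2$. In terms of orientations, the black vertices of $S$ are sources and the white ones are sinks. Grouping the pairs by their sum, we get
\begin{equation}\label{W}
W_n(S)=\E\bigl[1_{\mathcal A(S)}\,2^{-\#\{\text{cycles of $U$ that meet }S\}}\bigr],
\end{equation}
where the expectation is under $\mu_n\otimes\mu_n$. Here $\mathcal A(S)$ is the event that $S$ avoids the doubled edges and the colors of the vertices of $S$ alternate around every cycle. Pass to a subsequence along which $W_n(S)\to W(S)\in[0,1]$ for all finite $S\subset\Z^d$. The function $W$ is invariant under translations and reflections.

Suppose that $N=1$ with positive probability. By ergodicity this holds almost surely, and the line has a constant density $\rho>0$ in each color class. Fix a large $\ell$ divisible by $4$. Let $\theta_i$ be the reflection $u_i\mapsto1-u_i$. For $R\ge1$ and $r\ge0$, let $\xi_1,\ldots,\xi_4$ be uniform black vertices and $\xi_3',\xi_4'$ uniform white vertices of $[1,\ell]^d$, all independent, and all translated by $Re_1+re_2$. Define
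\begin{align*}
\alpha(R,r)&=\E\,W(\{\xi_1,\theta_1\xi_2,\theta_2\xi_3,\theta_1\theta_2\xi_4\}),\\
g(R,r)&=\E\,W(\{\xi_1,\theta_1\xi_2,\theta_2\xi'_3,\theta_1\theta_2\xi'_4\}).
\end{align*}
We show that the two iterated limits of $g$ differ, although reflection positivity forces them to agree.

First fix $r$ and let $R\to\infty$. In $g$, the vertices $\xi_1$ and $\theta_2\xi_3'$ have the same color and stay at bounded distance, while the other two move away. On the event in \eqref{W}, we can follow $U$ from each of these two vertices for $R$ steps in both directions, without closing a cycle or meeting the other one. In the limit they would be on distinct lines. Hence
\begin{equation}\label{g0}
\lim_{R\to\infty}g(R,r)=0\quad\text{for every }r.
\end{equation}

Next fix $R$. Take $r=0$, and let $Y_s$ be the conditional probability, given $(x,y)$, that $U$ has an oriented path of length at most $s$ from the white to the black vertex of $\{\xi_1,\theta_1\xi_2\}$. Exchanging $x$ and $y$ reverses the line. So by the ergodic theorem $\lim_s\E Y_s\ge\rho^2/4$ for all $R$, if $\ell$ was chosen large enough. For general $r$, the pair $(\theta_2\xi_3',\theta_1\theta_2\xi_4')$ is distributed as the translate of $(\xi_1,\theta_1\xi_2)$ by $-(2r+\ell)e_2$. If both pairs are joined by disjoint oriented paths from white to black, then the colors alternate. So for large even $r$, \eqref{W} gives
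$$g(R,r)\ge\tfrac14\E\bigl[Y_s\cdot Y_s\circ\tau^{2r+\ell}\bigr],$$
where $\tau$ is translation by $e_2$. The mean ergodic theorem for $\tau^4$ now yields
\begin{equation}\label{g1}
\limsup_{r\to\infty}g(R,r)\ge\rho^4/64\quad\text{for every }R.
\end{equation}

By \eqref{RP}, the form $\langle S,S'\rangle=W(\theta_2S\cup S')$ is positive semidefinite on the linear span of the finite subsets of $\{u_2\ge1\}$. The translation $\tau$ is symmetric for it. Let $\Phi$ be the expectation of $\{\xi_1,\theta_1\xi_2\}$ in this span for $r=0$, and let $\Phi'$ be that of $\{\xi_3',\theta_1\xi_4'\}$. Then
$$\alpha(R,r)=\|\tau^r\Phi\|^2,\qquad g(R,r)=\langle\Phi',\tau^{2r}\Phi\rangle,\qquad\|\Phi'\|\le1.$$
By Cauchy--Schwarz, $\alpha$ is log-convex in $r$. Being bounded, it is nonincreasing in $r$. Exchanging the two directions, it is nonincreasing in $R$ too. So it tends to its infimum $\alpha_*$ as $R,r\to\infty$. For $r'\ge r$,
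$$|g(R,r)-g(R,r')|^2\le\alpha(R,2r)-2\alpha(R,r+r')+\alpha(R,2r')\le\alpha(R,2r)-\alpha_*.$$
With \eqref{g1}, this gives $g(R,r)\ge\rho^4/128$ whenever $R$ and $r$ are both large, contradicting \eqref{g0}.

The last claim follows from Theorem \ref{switch}.
\end{proof}

\section{Concentration through domain walls}\label{sec.conc}

Write $V=|\T_n|$. Extend $F$ to a $1$-Lipschitz function of all edge sets, and put $G(x,y)=F(x)-F(y)$. We cut the cycles of $U$ at sparse random vertices, and let the pieces be oriented freely.

\begin{definition}
A \emph{marked configuration} $(M,x,y)$ consists of a set $M\subset\T_n$ of \emph{marks} and two edge sets, such that $U=x+y$ is $2$-regular and every unmarked vertex has degree $1$ in both $x$ and $y$. A \emph{wall} is a vertex whose degree in $x$ is $0$ or $2$. The \emph{pieces} are the unmarked cycles of $U$ and the arcs into which the marks cut the other cycles. Doubled edges are not pieces.
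\end{definition}

A wall is a source or a sink of the orientation, so every cycle contains an even number of walls. Give $(M,x,y)$ the weight $\zeta^{|M|}e^{\beta G(x,y)}$. Let $Z(\zeta,\beta)$ be the total weight. In this section $\Prob$ and $\E$ refer to the resulting probability measure.

Given $U$ and $M$, each piece has two orientations, and these can be chosen independently. There are at most $|M|$ more pieces than cycles. Also, $G$ has mean zero under $\mu_n\otimes\mu_n$. Therefore
\begin{equation}\label{Z}
Z(\zeta,0)\le(1+2\zeta)^VZ(0,0),\qquad Z(0,0)\le Z(0,\beta)\le Z(\zeta,\beta).
\end{equation}

\begin{lemma}\label{wall}
Fix $b>0$ and let $\beta=b\zeta$. If $\zeta\to0$ and $n\to\infty$, then $\limsup\E G/V\le0$, uniformly in $F$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{conc}]
Take $b=4/\eps$. By Lemma \ref{wall} we can fix $\zeta$ so that $\beta\E G\le\zeta V$ for all large $n$ and all $F$. By convexity, $\log Z(\zeta,\beta)\le\log Z(\zeta,0)+\beta\E G$. Jensen's inequality and \eqref{Z} give
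$$\mu_n\bigl(e^{\beta(F-\mu_n(F))}\bigr)\le\frac{Z(0,\beta)}{Z(0,0)}\le e^{3\zeta V}.$$
Hence $\mu_n(F-\mu_n(F)>\eps V)\le e^{-\zeta V}$. The same applies to $-F$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{wall}]
Take any sequence of triples $(\zeta,n,F)$ with $\zeta\to0$ and $n\to\infty$. We may pass to subsequences.

\step{Step 1: the view from a typical vertex.}
Since $|G|\le V$, \eqref{Z} gives $\E e^{|M|}\le e^{\beta V}(1+2e\zeta)^V$. So
\begin{equation}\label{marks}
\E|M|\le(b+6)\zeta V,
\end{equation}
and the entropy of $M$ is $o(V)$. The entropy of $\Prob$ is at least $\log Z(0,0)-\beta V$. Hence $(x,y)$ has entropy at least $(2h-o(1))V$. Translate the configuration by a uniform random vector. The marks disappear in the local limit, and by Lemma \ref{ext}(2) and Theorem \ref{unique} the limit of $(x,y)$ is $\mu\otimes\mu$.

We will also use that, given $(x,y)$, the vertices other than the walls are marked independently with probability $\zeta/(1+\zeta)$. So the lengths of pieces have exponential tails on the scale $1/\zeta$.

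\step{Step 2: the view from a wall.}
A \emph{wall state} is a marked configuration together with a wall $u$ and one of the two edges $e$ of $U$ at $u$. Let $\Q$ give each wall state the mass $\Prob(M,x,y)/(\zeta V)$. By \eqref{marks} the total mass is at most $2(b+6)$.

Let $\sigma$ be the piece that starts at $u$ with $e$. Flip $\sigma$ and remove the mark at $u$. This gives a marked configuration with the same $U$, and for given $u$ and $e$ the map is injective. If $|\sigma|\le C/\zeta$, then $\beta G$ changes by at most $2bC$. So for every event $\mathcal B$ concerning $(U,M\setminus\{u\})$ as seen from $u$,
\begin{equation}\label{ac}
\Q(\mathcal B)\le2e^{2bC}\,\Prob(\mathcal B)+2(b+6)(1+\zeta)^{-\lfloor C/\zeta\rfloor},
\end{equation}
where on the right $u$ is a uniform vertex.

Translate $u$ to the origin. Record the configuration $z=(x,y)$, the edge $e$, and the increments
$$\Gamma(S)=G(z\triangle S)-G(z)$$
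for all finite sets $S$ of coordinates of $z$. Since $|\Gamma(S)|\le|S|$, these data lie in a compact space. Let $\Q_\infty$ be a weak limit of $\Q$. By \eqref{ac} and Step 1, under $\Q_\infty$ the origin is the only wall, and the law of $U$ is absolutely continuous with respect to its law under $\mu\otimes\mu$. So the origin is on a line, and by Lemma \ref{notone} this line passes through a switch. (If $\Q_\infty=0$, the next step is trivial.)

A \emph{move} replaces $z$ by a finite modification $z\triangle S$ that again has a $2$-regular sum and exactly one wall. It also selects an edge at the new wall, replaces $\Gamma$ by $\Gamma(S\triangle\,\cdot\,)-\Gamma(S)$, and translates the new wall to the origin. A fixed move is a bijection between two cylinder sets, and it preserves $\Q_\infty$. Indeed, on the torus we move the mark together with the wall. The mass then changes by a factor of at most $e^{\beta|S|}\to1$, and the states with another mark nearby have vanishing mass by \eqref{ac}. There are countably many moves, so almost sure properties persist under all of them.

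\step{Step 3: walls have zero velocity.}
Flipping $e$ carries the wall to the other endpoint of $e$. If we select there the next edge of the line, we obtain an invertible $\Q_\infty$-preserving map. Let $\Gamma_s$ be the increment of $G$ when the first $s$ edges in the direction of $e$ are flipped. This is a Birkhoff sum for our map, with terms bounded by $2$. So the \emph{velocity} $v=\lim\Gamma_s/s$ of the ray exists almost everywhere. The inverse map moves the wall along the other ray, and forward and backward Birkhoff averages agree. Hence
\begin{equation}\label{opp}
\text{the two rays at the wall have opposite velocities.}
\end{equation}

Suppose that two states differ by a move, and that some end is attached to the wall in both. Flip this ray up to the same distant vertex in both states. The results differ in a bounded number of edges. Since $G$ is Lipschitz, the end has the same velocity in the two states.

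Now carry the wall along its line into a switch. Say it is a source; the case of a sink is symmetric. Of the four rays at the switch, three are outgoing and one is incoming. Take any two of the outgoing rays. One of the three patterns joins them to each other and joins the third to the incoming ray. Placing the source on the path between the chosen two gives a move. By \eqref{opp}, the velocities of the three outgoing rays satisfy
$$v_1+v_2=v_1+v_3=v_2+v_3=0.$$
So they all vanish, and $v=0$ almost everywhere. For fixed $s$, $\Gamma_s$ is a continuous function of the recorded data; we set it to $0$ on cycles shorter than $s$. Therefore
\begin{equation}\label{vzero}
\lim_{s\to\infty}\ \limsup\ \frac1s\int|\Gamma_s|\,d\Q=0,
\end{equation}
where the inner limit is along our sequence.

\step{Step 4: flipping a whole piece.}
Let $D_\sigma$ be the absolute value of the change in $G$ when the piece $\sigma$ is flipped. Thus $D_\sigma\le2|\sigma|$. Fix $C$. Let $\sigma$ be an arc of length at most $C/\zeta$, choose one of its two directions, and let $z_i$ be obtained from $z$ by flipping its first $i$ edges. Telescoping gives
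$$D_\sigma\le\frac1s\sum_{i=1}^{|\sigma|-s}|G(z_{i+s})-G(z_i)|+4s.$$
Add a mark at the wall that was created inside $\sigma$ in $z_i$, and select the next edge of $\sigma$. This gives a wall state. It determines the original marked configuration, $\sigma$ and $i$, and the probability of that configuration is at most $e^{2bC}V$ times its $\Q$-mass. There are at most $|M|$ arcs, so
$$\frac1V\,\E\sum_{\text{arcs }|\sigma|\le C/\zeta}D_\sigma\le\frac{e^{2bC}}s\int|\Gamma_s|\,d\Q+4s(b+6)\zeta.$$
By \eqref{vzero} the left side tends to $0$.

An unmarked cycle $\sigma$ becomes an arc when one mark is added to it. There are $|\sigma|$ ways to do so, and each multiplies the weight by $\zeta$. So the expected sum of $\zeta|\sigma|D_\sigma$ over unmarked cycles of length at most $C/\zeta$ is bounded by the sum above. Altogether, for fixed $\eta,C>0$,
\begin{equation}\label{mid}
\E\sum_{\eta/\zeta\le|\sigma|\le C/\zeta}D_\sigma=o(V),
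\end{equation}
where the sum is over all pieces.

\step{Step 5: conclusion.}
Condition on $U$ and $M$. If the pieces were oriented independently and uniformly, $G$ would have mean $0$ by symmetry. Under $\Prob$, the conditional probability of an orientation of $\sigma$, given all the others, differs from $1/2$ by at most $\frac12\min(1,\beta D_\sigma)$. Couple the two laws by revealing the pieces one at a time. By Jensen's inequality, they disagree on $\sigma$ with probability at most the conditional mean of this bound. Hence
$$\E G\le\E\sum_\sigma|\sigma|\min(1,\beta D_\sigma).$$
The total length of the pieces is at most $V$. Those shorter than $\eta/\zeta$ contribute at most $2b\eta V$. Those longer than $C/\zeta$ contribute at most $(2e^{-C/2}+o(1))V$, by the end of Step 1. The rest contribute at most $bC$ times the left side of \eqref{mid}. Let $\eta\to0$ and $C\to\infty$.
\end{proof}

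\section{Factor of iid through optimal couplings}\label{sec.fiid}

For two laws of random edge sets, let $\dist$ be the minimum over all couplings of the expected number of edges where the samples differ. The passage from concentration to a coding follows a familiar route in Ornstein theory; compare \cite{MS} and \cite{Ad}. We give a direct argument, which is the construction of \cite{Ti} with optimal couplings in place of monotone ones.

\begin{corollary}\label{fd}
For every $\eps>0$ there is a $\delta>0$ such that for all large cubes $\Lambda$, any two measures on $\Omega_\Lambda$ with entropy at least $(h-\delta)|\Lambda|$ are at distance at most $\eps|\Lambda|$.
\end{corollary}

\begin{proof}
Let $\kappa$ be such a measure. By Lemma \ref{ext}(1), the relative entropy of $\hat\kappa$ with respect to $\mu_n$ is at most $(\delta+o(1))V$. So an event of $\mu_n$-probability at most $e^{-cV}$ has $\hat\kappa$-probability at most $\delta/c+o(1)$. Apply this to the event in Theorem \ref{conc}, with $\eps'$ in place of $\eps$. We get $|\hat\kappa(F)-\mu_n(F)|\le(\eps'+\delta/c+o(1))V$ for all $1$-Lipschitz $F$. By Kantorovich duality the same bound holds for $\dist(\hat\kappa,\mu_n)$. Restrict to $E(\Lambda)$, and choose first $\eps'$ and then $\delta$ small.
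\end{proof}

\begin{proof}[Proof of Theorem \ref{fiid}]
For a finite vertex set $B$ let $\mu_B$ be the marginal of $\mu$ on the edges with both endpoints in $B$. Let $Q$ be a cube of even side $L$, and condition on all edges that are not inside $Q$. By the Gibbs property, the conditional law depends only on the edges leaving $Q$. So its expected entropy is at least $hL^d-O(L^{d-1})$, while its entropy never exceeds $\log|\Omega_Q|=(h+o(1))L^d$. By Markov's inequality and Corollary \ref{fd}, its expected distance from $\mu_Q$ is at most $\eps_LL^d$, where $\eps_L\to0$. Revealing disjoint cubes $Q_1,\ldots,Q_r$ of side $L$ one at a time, and using the convexity of $\dist$, we get
\begin{equation}\label{abi}
\dist\Bigl(\mu|_{Q_1,\ldots,Q_r},\ \bigotimes_i\mu_{Q_i}\Bigr)\le\eps_LL^dr,
\end{equation}
where the first measure is the joint law of the edges inside the $Q_i$.

By \cite[Lemma 3]{Ti}, there are fiid partitions $\mathcal P_1,\mathcal P_2,\ldots$ of $\Z^d$ into finite sets, each coarser than the previous one, such that every edge eventually lies inside a class. Call a vertex $(m,L)$-\emph{bad} if its $\mathcal P_m$-class does not contain the cube of radius $L$ around it. For fixed $L$, the probability of being bad tends to $0$ as $m\to\infty$.

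Let $m<m'$. Let $B\in\mathcal P_{m'}$ be the union of the classes $B_1,\ldots,B_s\in\mathcal P_m$. Regard $\bigotimes_i\mu_{B_i}$ as a random subgraph of $B$ with no edges between different $B_i$. Take a grid of cubes of side $L$, and keep those cubes that are contained in a single $B_i$. On these cubes, \eqref{abi} compares both $\mu_B$ and $\bigotimes_i\mu_{B_i}$ to the same product measure. Counting the remaining edges, we obtain
\begin{equation}\label{merge}
\dist\Bigl(\mu_B,\bigotimes_i\mu_{B_i}\Bigr)\le(2\eps_L+d/L)|B|+d\,\#\{(m,L)\text{-bad vertices in }B\}.
\end{equation}
Choose $L_j$ and then $m_1<m_2<\cdots$ so that $2\eps_{L_j}+d/L_j+d\,\Prob(0\text{ is }(m_j,L_j)\text{-bad})\le2^{-j}$.

Split the label of each vertex into countably many independent labels, and reserve one of them for the partitions. Let $\omega_1$ consist of independent samples from $\mu_B$, $B\in\mathcal P_{m_1}$. Given $\omega_j$, obtain $\omega_{j+1}$ by applying in each $B\in\mathcal P_{m_{j+1}}$ an optimal coupling for \eqref{merge}, using fresh labels in $B$.

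This can be done equivariantly. Fix one optimal coupling for each automorphism class of partitioned finite sets, and average it over the stabilizer; it remains optimal because $\mu$ is automorphism invariant. Then use one fresh label to order the vertices of $B$, and another to sample from the conditional law.

Each $\omega_j$ is a fiid. Given the partitions, it has law $\bigotimes_{B\in\mathcal P_{m_j}}\mu_B$, so its law converges weakly to $\mu$. By \eqref{merge} and the Mass Transport Principle, the expected number of edges at the origin where $\omega_j$ and $\omega_{j+1}$ differ is at most $2\cdot2^{-j}$. By the Borel--Cantelli lemma every edge changes only finitely often. The almost sure limit of the $\omega_j$ is a factor of iid with law $\mu$.
\end{proof}

\begin{remark}
The coding is not shown to be finitary: unlike in the monotone setting of \cite{Ti}, nothing certifies that an edge has changed for the last time. We also do not treat the measures that maximize entropy at a prescribed nonzero mean current. Section \ref{sec.unique} uses reflection symmetry, which these measures lack.
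\end{remark}

\end{document}
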